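\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
\newcommand{\na}{\nabla}
\newcommand{\De}{\Delta}
\newcommand{\pa}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Concentration and local uniqueness for soap bubbles]{Bubbling, concentration and local uniqueness for soap bubbles in Riemannian manifolds}
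\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that closed embedded hypersurfaces of constant mean curvature in a Riemannian manifold shrink to a point. Must that point be critical for the scalar curvature? This was known in dimension three for topological spheres satisfying an area bound [P.~Laurain, Int. Math. Res. Not. (2012)]. We prove it in every dimension, with no assumption on topology, area or stability, and with the optimal linear estimate. We also prove a local Alexandrov theorem: near a nondegenerate maximum point of the scalar curvature, the only closed connected embedded hypersurfaces of constant mean curvature are the spheres constructed by Ye. The proofs rest on a tensorial version of Reilly's identity for the torsion function, whose error terms are controlled independently of the number of bubbles.
\end{abstract}

\maketitle

\section{Introduction}

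By Alexandrov's Soap Bubble Theorem, round spheres are the only closed connected embedded hypersurfaces of $\RR^N$ with constant mean curvature (CMC). A Riemannian manifold is almost Euclidean at small scales, so one expects some trace of this rigidity in small geodesic balls. The relevant quantity is the scalar curvature $\Sc$. Ye \cite{Ye} showed that a punctured neighbourhood of a nondegenerate critical point of $\Sc$ is foliated by CMC spheres $S_r$ of mean curvature $1/r$, which are small perturbations of geodesic spheres. See \cite{PX} for the degenerate case.

Two converse questions arise (see \cite{La} and the survey \cite{Pa}).
\begin{enumerate}[(A)]
\item If every neighbourhood of $p$ contains a closed embedded CMC hypersurface, is $p$ a critical point of $\Sc$?
\item When are Ye's spheres the only closed connected embedded CMC hypersurfaces near $p$?
\end{enumerate}
Both questions are understood for hypersurfaces known to be close to a single sphere, such as leaves of suitable foliations \cite{Ye} and boundaries of small isoperimetric regions \cite{Dr,Na}. Beyond this case, the best result on (A) known to us is that of Laurain \cite{La}. He gave a positive answer for embedded topological spheres in dimension three whose area is $O(H^{-2})$, where $H$ is the mean curvature. Uniqueness among all embedded hypersurfaces is known in ambient spaces with symmetry. An example is Brendle's theorem \cite{Br} for a class of warped products with radially non-increasing scalar curvature.

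The obstacle is \emph{bubbling}. A CMC hypersurface may consist of many spheres of radius about $r=1/H$ joined by necks, as in the examples of Butscher and Mazzeo \cite{BM}. In a ball of radius $d\gg r$ there is no a priori bound on the number of these spheres. Moreover, the metric differs from the Euclidean one by $O(d^2)$, whereas the scalar curvature affects each bubble only at order $r^2$. Hence one cannot conclude from the Euclidean stability theorems, either those allowing bubbling \cite{CM,JN,Po} or the sharp ones for a single ball (see \cite{FZ} and its references).

Our starting point is the approach of Poggesi \cite{Po} to Euclidean bubbling. It uses Reilly's identity \cite{Re} for the torsion function $u$, in the form found in \cite{MP}. This identity controls a deficit made of the traceless Hessian of $u$ and the oscillation of $u_\nu$. A one-sided bound on $H$ controls $\na u$, and the bubbles are then detected through $u$ and its moments. The new ingredient here is a tensorial version of the identity (Proposition \ref{prop:identity}). It expresses the variation of the capillary energy under an arbitrary change of the metric as the sum of three terms: one controlled \emph{linearly} by the deficit, the variation of the scalar curvature, and a lower order remainder. We then test this formula with vector fields, as in the classical balancing argument \cite{KKS}; see \cite{LM} for a similar use of almost translations on small Willmore surfaces.

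Throughout, $(M,g)$ is a smooth closed Riemannian manifold of dimension $N\ge3$. The mean curvature $H$ is the average of the principal curvatures with respect to the outer normal. Our first result answers (A).

\begin{thm}\label{thm:A}
There are constants $d_0,C>0$, depending only on $(M,g)$, with the following property. If a geodesic ball $B_d(p)$ with $d\le d_0$ contains a closed embedded CMC hypersurface, then
\begin{equation}\label{eq:A}
|\na\Sc(p)|\le C\,d .
\end{equation}
In particular, closed embedded CMC hypersurfaces can shrink only to critical points of $\Sc$.
\end{thm}

The second result answers (B) at nondegenerate maximum points, with no symmetry assumption. The spheres $S_r$ are described in Proposition \ref{prop:Ye}.

\begin{thm}\label{thm:B}
Assume that $\na\Sc(p)=0$ and that $\na^2\Sc(p)$ is negative definite. Then there is $d_1>0$ such that every closed connected embedded CMC hypersurface contained in $B_{d_1}(p)$ is one of Ye's spheres $S_r$.
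\end{thm}

\begin{rem}
\begin{enumerate}[(i)]
\item Both theorems are local, so they hold near a point of any smooth Riemannian manifold. Nothing is assumed about topology, area, stability, or the size of $H$.
\item The rate in \eqref{eq:A} is optimal. To see this, take $p$ at distance $d/2$ from a nondegenerate critical point, and consider the spheres $S_r$ around that point with $r\ll d$.
\item We make no uniqueness claim at the other critical points of $\Sc$.
\end{enumerate}
\end{rem}

CMC hypersurfaces with $H\to\infty$ can also condense on larger sets, such as minimal submanifolds \cite{MMP} and geodesic segments \cite{BM}. The same identity gives a general necessary condition for this.

\begin{thm}\label{thm:C}
Let $\Om_k\subset M$ be smooth domains whose boundaries have constant mean curvature $H_k\to+\infty$. Assume that $\pa\Om_k$ converges to $K$ in the Hausdorff distance, and that the normalized volume measures of $\Om_k$ converge weakly to $\mu$. Then there are $\theta\in[0,1]$ and a measure $T$, supported in $K$ and with values in symmetric $2$-tensors, such that
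\[
|T|\le C(N)\tr T,\qquad (\tr T)(M)=1-\theta,\qquad \int_M\na X:dT=\theta\int_M X(\Sc)\,d\mu
\]
for every smooth vector field $X$.
\end{thm}

Thus $T$ is a stress that balances a load proportional to $\na\Sc$. We do not claim that the supports of $T$ and $\mu$ fill $K$.

Section \ref{sec:prel} contains the bounds for the torsion function and the integral identities. The three theorems are proved in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prel}

Up to and including Proposition \ref{prop:identity}, $\Om\subset M$ is a smooth domain with nonempty boundary $\Si$ and outer unit normal $\nu$, and we assume that
\begin{equation}\label{eq:norm}
H\equiv1\ \text{ on }\Si,\qquad \Ric\ge-\tfrac14\, g\ \text{ in }\Om .
\end{equation}
In this part, constants $C$ depend only on $N$. We identify symmetric $2$-tensors with endomorphisms and write $A:B$ for their scalar product. Volume and area elements are omitted.

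Let $u$ be the torsion function of $\Om$, that is, $\De u=N$ in $\Om$ and $u=0$ on $\Si$. Set
\[
v:=-u,\qquad \xi:=\na u,\qquad E:=\na^2u-g,\qquad P:=\frac{|\xi|^2-1}{2}+v,\qquad \eta:=u_\nu-1 .
\]
Up to a constant, $P$ is Weinberger's function \cite{We}. On the Euclidean unit ball, $E$, $P$ and $\eta$ vanish. The Ricci identity gives
\begin{equation}\label{eq:int}
\tr E=0,\qquad \dv E=\Ric\xi,\qquad \na P=E\xi,\qquad \De P=|E|^2+\Ric(\xi,\xi).
\end{equation}
On $\Si$ we have $u_{\nu\nu}+(N-1)u_\nu=N$, and hence
\begin{equation}\label{eq:bdry}
\xi=(1+\eta)\nu,\qquad P=\eta+\tfrac12\eta^2,\qquad P_\nu=-(N-1)(\eta+\eta^2).
\end{equation}

The \emph{deficit measure} and its total mass are
\[
\cD:=|E|^2\,dx|_{\Om}+(N-1)\,\eta^2\,dS|_{\Si},\qquad D:=\cD(\ol\Om).
\]
Integrating $\dv(\phi\na P)$ we obtain, for every smooth $\phi$,
\begin{equation}\label{eq:green}
\int\phi\,d\cD+\int_\Om\phi\Ric(\xi,\xi)+\int_\Om\na\phi\cdot\na P=-(N-1)\int_\Si\phi\,\eta .
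\end{equation}
For $\phi=1$ this is the Riemannian form of the identity used in \cite{MP,Po}:
\begin{equation}\label{eq:reilly}
D+\int_\Om\Ric(\xi,\xi)=(N-1)\big(|\Si|-N|\Om|\big).
\end{equation}

\begin{lem}\label{lem:bounds}
In $\ol\Om$ we have $\dist_\Si\le2$, $0\le v\le4$ and $|\xi|\le2$. In particular $|\eta|\le1$. Moreover, for every smooth $\phi\ge0$,
\begin{equation}\label{eq:poinc}
\int_\Om\phi P^2\le C\int\phi\,d\cD+C\int_\Om|\na\phi|P^2 .
\end{equation}
In particular, $\int_\Om P^2\le CD$.
\end{lem}

\begin{proof}
Along a geodesic that minimizes the distance to $\Si$, the mean curvature $H_t$ of the parallel hypersurfaces satisfies $H_t'\ge H_t^2-1/4$ and $H_0=1$. Hence $H_t\ge1$ and $H_t'\ge H_t^2/2$. It follows that $\dist_\Si\le2$, and that $\De\dist_\Si\le-(N-1)$ in the barrier sense. By comparison, $0\le v\le\frac N{N-1}\dist_\Si$. Thus $v\le4$ in $\Om$ and $|\xi|\le2$ on $\Si$. Bochner's formula gives
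\[
\tfrac12\De\big(|\xi|^2+\tfrac14u^2\big)\ge|\na^2u|^2-\tfrac N4v\ge0,
\]
so $|\xi|\le2$ in $\Om$.

For \eqref{eq:poinc}, integrate
\[
\dv(\phi P^2\xi)=N\phi P^2+2\phi P\,E(\xi,\xi)+P^2\,\na\phi\cdot\xi,
\]
and use Young's inequality together with the bound $|P|\le\frac32|\eta|$ on $\Si$.
\end{proof}

We need some notation for error terms. For a tensor field $A$, the symbol $\lan A\ran$ denotes a finite linear combination of integrals over $\Om$ of complete contractions of $v^jA\otimes\xi\otimes\dots\otimes\xi$, with $j\ge0$. The coefficients do not depend on $M$, $g$, $\Om$ or $A$. The symbol $\lan A\ran_\Si$ is defined in the same way, with $\Si,\eta,\nu$ in place of $\Om,v,\xi$. The letter $F$ stands for $E$ or $P$, and the choice may change at each occurrence. By Lemma \ref{lem:bounds},
\[
|\lan A\ran|\le C\int_\Om|A|,\qquad |\lan A\ran_\Si|\le C\int_\Si|A|,\qquad \int_\Om|F|^2\le CD .
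\]
Since $\na v=-\xi$ and $v=0$ on $\Si$, every smooth vector field $Y$ satisfies
\begin{equation}\label{eq:ibp}
\int_\Om v^j\,Y\cdot\xi=\frac1{j+1}\int_\Om v^{j+1}\dv Y .
\end{equation}

The next lemma says that the moments of $(v,\xi)$ are approximately those of a union of unit balls.

\begin{lem}\label{lem:moments}
Let $A$ be a smooth tensor field of order $k$, and set $I_j(A):=\int_\Om v^jA(\xi,\dots,\xi)$.
\begin{enumerate}[(i)]
\item If $k$ is odd, then $I_j(A)=\lan A\otimes F\ran+\lan\na A\ran$. Consequently, every expression $\lan A\ran$ has this form.
\item If $k$ is even, then
\[
I_j(A)=\int_\Om\ol A+\lan A\otimes F\ran+\lan\na A\otimes F\ran+\lan\na^2A\ran ,
\]
where $\ol A(x)$ is the average of $\big(\frac{1-|y|^2}2\big)^jA_x(y,\dots,y)$ over the unit ball of $T_xM$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $A$ is symmetric. For $k\ge1$, \eqref{eq:ibp} and $\na\xi=g+E$ give
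\begin{equation}\label{eq:rec1}
I_j(A)=\frac{k-1}{j+1}\,I_{j+1}(\tr A)+\frac1{j+1}\,I_{j+1}(\dv A)+\lan A\otimes E\ran .
\end{equation}
The first term on the right is absent if $k=1$, so the formula in (i) follows by induction. The last assertion of (i) holds because a complete contraction of $A\otimes\xi^{\otimes l}$ requires $l\equiv k$ modulo $2$.

For $k=0$, we insert $1=|\xi|^2+2v-2P$ and use \eqref{eq:ibp} to get
\begin{equation}\label{eq:rec2}
I_j(A)=\Big(2+\frac N{j+1}\Big)I_{j+1}(A)+\frac1{j+1}\,I_{j+1}(\na A)-2\int_\Om v^jAP .
\end{equation}
Let $k$ be even. We reduce $k$ to $0$ by \eqref{eq:rec1}, and then $j$ to $0$ by \eqref{eq:rec2}. The terms containing a derivative of $A$ have odd order, and we apply (i) to them. This proves (ii), with a universal multiple of the full trace of $A$ in place of $\ol A$. The same recursions hold with no error terms for a constant tensor on the Euclidean unit ball, and this identifies the multiple.
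\end{proof}

With $v_0:=(1-|y|^2)/2$ and $\kappa:=\frac1{(N+2)(N+4)}$, the averages over the unit ball that we need are
\begin{equation}\label{eq:averages}
\begin{gathered}
v_0\mapsto\frac1{N+2},\qquad y_iy_j\mapsto\frac{\delta_{ij}}{N+2},\qquad v_0^2\mapsto2\kappa,\qquad v_0\,y_iy_j\mapsto\kappa\,\delta_{ij},\\
y_iy_jy_ky_l\mapsto\kappa\,(\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}).
\end{gathered}
\end{equation}

Now fix a smooth symmetric $2$-tensor field $h$ on $\ol\Om$. For $k=2,3,4$, let $A_k$ stand for any of the tensors $\na^kh$ and $\na^ih\otimes\na^j\Ric$ with $i+j=k-2$. A \emph{remainder} is a sum of terms of the types
\begin{equation}\label{eq:rem}
\lan\na h\otimes F\otimes F\ran,\qquad \lan\eta^2\,\na h\ran_\Si,\qquad \lan A_2\otimes F\ran,\qquad \lan A_3\otimes F\ran,\qquad \lan A_4\ran .
\end{equation}
We write $\approx$ for equality up to a remainder. By Lemma \ref{lem:moments}(i),
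\begin{equation}\label{eq:odd}
\lan A_3\ran\approx0 .
\end{equation}
Terms of type $\lan\na h\otimes F\ran$ are not remainders, and in general they would be too large for our purposes. The next lemma disposes of those that occur.

\begin{lem}\label{lem:linear}
Let the $1$-tensor $b$ and the $3$-tensor $a$ be obtained linearly from $\na h$ by permutations, traces and products with $g$. Assume that $a$ is symmetric in its last two entries. Then
\[
\int_\Om P\,b(\xi)\approx0,\qquad \int_\Om a(\na P,\xi,\xi)\approx0,\qquad \int_\Om v\,E^{ij}a_{ijk}\xi^k\approx0 .
\]
\end{lem}

\begin{proof}
Using \eqref{eq:ibp} twice, together with \eqref{eq:int} and \eqref{eq:odd}, we find
\[
\int_\Om P\,b(\xi)\approx\int_\Om v\,E(b,\xi)=\frac12\int_\Om v^2\big(\Ric(\xi,b)+E:\na b\big)\approx0 .
\]
The divergence theorem, \eqref{eq:bdry} and this first claim give
\begin{equation}\label{eq:lin1}
\begin{split}
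\int_\Om a(\na P,\xi,\xi)&=\int_\Si P\,a(\nu,\xi,\xi)-\int_\Om P\big(\na^ia_{ijk}\,\xi^j\xi^k+2(g+E)^{ij}a_{ijk}\xi^k\big)\\
&\approx\int_\Si\eta\,a(\nu,\nu,\nu).
\end{split}
\end{equation}
Let $\hat a$ be the full symmetrization of $a$. Apply \eqref{eq:green} with $\phi=a(\xi,\xi,\xi)$. By \eqref{eq:odd}, and by \eqref{eq:lin1} for $\hat a$,
\[
-(N-1)\int_\Si\eta\,a(\nu,\nu,\nu)\approx3\int_\Om\hat a(\na P,\xi,\xi)\approx3\int_\Si\eta\,a(\nu,\nu,\nu).
\]
Hence $\int_\Si\eta\,a(\nu,\nu,\nu)\approx0$, and the second claim follows from \eqref{eq:lin1}. Finally, $\na P=E\xi$, \eqref{eq:ibp} and \eqref{eq:odd} give
\[
\int_\Om a(\na P,\xi,\xi)=\int_\Om v\,\na_l\big(E^{il}a_{ijk}\xi^j\xi^k\big)\approx2\int_\Om v\,E^{ij}a_{ijk}\xi^k ,
\]
which proves the third claim.
\end{proof}

Define
\[
\cS(h):=\int_\Si\big(\tr h-h(\nu,\nu)\big)-(N-1)\int_\Om\tr h,\qquad \Sc'(h):=-\De\tr h+\dv\dv h-\Ric:h .
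\]
Thus $\cS(h)$ is twice the variation of $|\Si|-(N-1)|\Om|$ when $g$ varies in the direction $h$. Likewise, $\Sc'(h)$ is the variation of the scalar curvature \cite[Theorem 1.174]{Be}. The first variation formula and the diffeomorphism invariance of the scalar curvature give, for every vector field $X$,
\begin{equation}\label{eq:diffeo}
\cS(\mathcal L_Xg)=0,\qquad \Sc'(\mathcal L_Xg)=X(\Sc).
\end{equation}
For $h=g$, the following identity is a consequence of \eqref{eq:reilly} and Lemma \ref{lem:moments}.

\begin{prop}\label{prop:identity}
Assume \eqref{eq:norm}. There is a measure $\cQ$ on $\ol\Om$, with values in symmetric $2$-tensors, such that
\begin{equation}\label{eq:Q}
\tr\cQ=\cD,\qquad |\cQ|\le C\big(\cD+P^2\,dx|_\Om\big),
\end{equation}
and, for every smooth symmetric $2$-tensor field $h$,
\begin{equation}\label{eq:main}
\cS(h)=\int h:d\cQ-\frac1{N+2}\int_\Om\Sc'(h)+\cR(h).
\end{equation}
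Here $\cR(h)$ is a remainder whose expression depends only on $N$.
\end{prop}

\begin{proof}
By linearity, we may treat the trace part and the traceless part of $h$ separately.

{\bf Step 1.} Let $h=\phi g$. The divergence theorem and \eqref{eq:ibp} give
\[
\int_\Si\phi\,(1+\eta)=N\int_\Om\phi+\int_\Om v\De\phi .
\]
Combining this with \eqref{eq:green}, we obtain
\[
\cS(\phi g)=\int\phi\,d\cD+\int_\Om\big(\phi\Ric(\xi,\xi)+(N-1)\,v\De\phi\big)+\int_\Om E(\na\phi,\xi).
\]
The last integral equals $\int_\Om v\,\big(\Ric(\xi,\na\phi)+E:\na^2\phi\big)\approx0$. By Lemma \ref{lem:moments}(ii) and \eqref{eq:averages},
\[
\cS(\phi g)\approx\int\phi\,d\cD+\frac1{N+2}\int_\Om\big(\phi\Sc+(N-1)\De\phi\big)=\int\phi\,d\cD-\frac1{N+2}\int_\Om\Sc'(\phi g).
\]

{\bf Step 2.} Let $\tr h=0$, so that $\cS(h)=-\int_\Si h(\nu,\nu)$. Set $q:=h(\xi,\xi)$, and consider the vector field
\[
Z:=q\,(\xi-\na P)-(N+2)(P+u)\,h\xi+(N+2)\,u\,Eh\xi .
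\]
On $\Si$, \eqref{eq:bdry} gives
\begin{equation}\label{eq:flux}
\begin{split}
Z\cdot\nu&=h(\nu,\nu)\Big[(1+\eta)^3\big(1+(N-1)\eta\big)-(N+2)\,\eta\,(1+\eta)\big(1+\tfrac\eta2\big)\Big]\\
&=h(\nu,\nu)\big[1+\eta^2\pi(\eta)\big],
\end{split}
\end{equation}
where $\pi$ is a polynomial. Indeed, the coefficient of $\eta$ is $3+(N-1)-(N+2)=0$.

In $\Om$, put $\ell:=h\xi\cdot E\xi$ and $\sigma:=E^{ij}\,\na_ih_{jk}\,\xi^k$. From \eqref{eq:int} we compute
\begin{align*}
\dv(q\xi)&=(N+2)q+2\ell+(\na_\xi h)(\xi,\xi),\\
\dv(q\na P)&=2\ell+q|E|^2+q\Ric(\xi,\xi)+2\,Eh\xi\cdot E\xi+(\na_{\na P}h)(\xi,\xi),\\
\dv\big((P+u)h\xi\big)&=q+\ell+(P+u)\big(h:E+(\dv h)(\xi)\big),\\
\dv(uEh\xi)&=\ell+u\big(h:E+h:E^2+\Ric(\xi,h\xi)+\sigma\big).
\end{align*}
The terms $q$, $\ell$ and $u\,h:E$ cancel in $\dv Z$. Setting
\[
G(h):=q|E|^2+2\,Eh\xi\cdot E\xi+(N+2)\big(P\,h:E+v\,h:E^2\big),
\]
we are left with
\begin{align*}
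\dv Z={}&-G(h)-q\Ric(\xi,\xi)-(N+2)\,v\Ric(\xi,h\xi)\\
&+(\na_\xi h)(\xi,\xi)+(N+2)\,v\,(\dv h)(\xi)\\
&-(\na_{\na P}h)(\xi,\xi)-(N+2)\,P\,(\dv h)(\xi)-(N+2)\,v\sigma .
\end{align*}
The integral of the third line is a remainder, by Lemma \ref{lem:linear}. For the second line, \eqref{eq:ibp} gives
\begin{gather*}
\int_\Om(\na_\xi h)(\xi,\xi)=\int_\Om v\big((\De h)(\xi,\xi)+2(\dv h)(\xi)+2\sigma\big),\\
\int_\Om v\,(\dv h)(\xi)=\frac12\int_\Om v^2\dv\dv h .
\end{gather*}
Using again that $\int_\Om v\sigma\approx0$, we obtain
\[
\int_\Om\big(\dv Z+G(h)\big)\approx\int_\Om\Big(v(\De h)(\xi,\xi)+\frac{N+4}2\,v^2\dv\dv h-q\Ric(\xi,\xi)-(N+2)\,v\Ric(\xi,h\xi)\Big).
\]
We apply Lemma \ref{lem:moments}(ii) and \eqref{eq:averages}. Since $\tr h=0$, the four terms on the right have averages
\[
0,\qquad (N+4)\,\kappa\dv\dv h,\qquad -2\kappa\Ric:h,\qquad -(N+2)\,\kappa\Ric:h .
\]
Their sum is $\Sc'(h)/(N+2)$. By \eqref{eq:flux} and the divergence theorem,
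\[
\cS(h)\approx\int_\Om G(h)+\int_\Si\eta^2\pi(\eta)\,h(\nu,\nu)-\frac1{N+2}\int_\Om\Sc'(h).
\]

{\bf Step 3.} For a general $h$, with traceless part $h^\circ$, define
\[
\int h:d\cQ:=\frac1N\int\tr h\,d\cD+\int_\Om G(h^\circ)+\int_\Si\eta^2\pi(\eta)\,h^\circ(\nu,\nu).
\]
Then \eqref{eq:main} follows from Steps 1 and 2, and \eqref{eq:Q} follows from Lemma \ref{lem:bounds}.
\end{proof}

We now drop \eqref{eq:norm} and recall Ye's construction in the form that we need. Fix $\alpha\in(0,1)$ and a smooth orthonormal frame near $p$, which identifies each nearby tangent space with $\RR^N$. For $z$ near $p$ and $w\in C^{2,\alpha}(\mathbb S^{N-1})$, set
\[
\Si(r,z,w):=\big\{\exp_z\big(r(1+w(\omega))\,\omega\big):\omega\in\mathbb S^{N-1}\big\}.
\]

\begin{prop}[Ye \cite{Ye}; see also \cite{PX}]\label{prop:Ye}
Let $p$ be a nondegenerate critical point of $\Sc$. There are $\varepsilon,r_0>0$ such that, for $0<r<r_0$, exactly one pair $(z,w)$ has the following properties: $\dist(z,p)<\varepsilon$, $\|w\|_{C^{2,\alpha}}<\varepsilon$, $w$ is $L^2$-orthogonal to the linear functions, and $\Si(r,z,w)$ has mean curvature $1/r$. We call this hypersurface $S_r$. Moreover, $\dist(z,p)=O(r^2)$, and $w=O(r^2)$ in every $C^k$ norm.
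\end{prop}

We recall the argument, since we use the uniqueness assertion. The quantity $rH$ extends smoothly across $r=0$, and the kernel of its linearization in $w$ at $r=0$, $w=0$ consists of the linear functions. The implicit function theorem gives a unique small $w(r,z)=O(r^2)$, orthogonal to them, for which $rH-1=\Phi(r,z)\cdot\omega$ with $\Phi(r,z)\in\RR^N$. The map $\Phi$ is smooth and odd in $r$. The expansion of the mean curvature of geodesic spheres gives $\Phi=c\,r^3\na\Sc(z)+O(r^5)$ with $c\ne0$. One concludes by applying the implicit function theorem to $r^{-3}\Phi$.

\section{Proofs of the main results}\label{sec:proofs}

Let $\Om$ be a smooth domain whose boundary $\Si$ has constant mean curvature $1/r>0$. If $r$ is small, \eqref{eq:norm} holds for the metric $\bar g:=r^{-2}g$. From now on, all the objects of Section \ref{sec:prel}, as well as volumes and areas, refer to $\bar g$. The function $\Sc$, the balls $B_d(p)$ and the norms of vector fields still refer to $g$. Constants may now depend on $(M,g)$.

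Given a vector field $X$, let $h:=\frac12\mathcal L_X\bar g$. As an endomorphism, $h$ is the symmetric part of $\na X$ and does not depend on $r$. With respect to $\bar g$ we therefore have
\[
|\na h|\le Cr\|X\|_{C^5},\qquad |A_k|\le Cr^k\|X\|_{C^5}\quad(k=2,3,4).
\]
Set $c_N:=\frac1{2(N+2)}$. The scalar curvature of $\bar g$ is $r^2\Sc$, so \eqref{eq:diffeo} and \eqref{eq:main} give the balance law
\begin{equation}\label{eq:balance}
\int h:d\cQ+\cR(h)=c_N\,r^2\int_\Om X(\Sc).
\end{equation}
By \eqref{eq:rem}, \eqref{eq:Q} and Lemma \ref{lem:bounds},
\begin{equation}\label{eq:errors}
|\cQ|(\ol\Om)\le CD,\qquad |\cR(h)|\le C\|X\|_{C^5}\Big(rD+r^2\sqrt{D|\Om|}+r^4|\Om|\Big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take $d_0$ small, and in particular smaller than the injectivity radius. Let $\Si$ be a connected component of the given hypersurface. By the Jordan--Brouwer theorem, $\Si$ bounds a domain $\Om\subset B_d(p)$. At a point of $\Si$ farthest from $p$, comparison with a geodesic sphere gives $H\ge1/(2d)$. Thus $r=1/H$ satisfies $0<r\le2d$.

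{\bf Step 1.} Let $\delta$ be the $g$-distance from $p$, and let $X_0$ be the $g$-gradient of $\delta^2/2$. In $B_d(p)$ we have $\|X_0\|_{C^5}\le C$, and the corresponding tensor $h_0$ satisfies
\begin{equation}\label{eq:h0}
|h_0-\bar g|\le C\delta^2 .
\end{equation}
Since $\tr\cQ=\cD$, it follows that $\int h_0:d\cQ\ge(1-Cd^2)D$. We insert this in \eqref{eq:balance}, and use \eqref{eq:errors} and Young's inequality. For $d_0$ small, we obtain
\begin{equation}\label{eq:virial}
\frac D2\le c_N\,r^2\int_\Om X_0(\Sc)+Cr^4|\Om| .
\end{equation}
As $|X_0(\Sc)|\le Cd$ and $r\le2d$, we deduce that $D\le C\,d\,r^2|\Om|$.

{\bf Step 2.} Let $e\in T_pM$ be a unit vector, and let $X$ be the field with constant components $e$ in normal coordinates at $p$. Then $\|X\|_{C^5}\le C$ and $X(\Sc)=e\cdot\na\Sc(p)+O(d)$ in $\Om$. By Step 1 and \eqref{eq:errors}, the left-hand side of \eqref{eq:balance} is at most $C\,d\,r^2|\Om|$ in absolute value. Dividing by $r^2|\Om|$ gives $|e\cdot\na\Sc(p)|\le Cd$, which is \eqref{eq:A}.
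\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\Si_k\subset B_{d_k}(p)$ be closed connected embedded CMC hypersurfaces, with $d_k\to0$. As above, $\Si_k=\pa\Om_k$ has mean curvature $1/r_k$ with $0<r_k\le2d_k$. It is enough to prove that $\Si_k=S_{r_k}$ along a subsequence. We usually omit the index $k$, and we pass to subsequences without relabelling.

{\bf Step 1.} \emph{The rescaled domains are bounded.} By assumption, $X_0(\Sc)\le-c\,\delta^2$ near $p$ for some $c>0$. Hence \eqref{eq:virial} gives
\[
D+r^2\int_\Om\delta^2\le Cr^4|\Om| .
\]
By Chebyshev's inequality, half of the volume of $\Om$ lies in $\{\delta\le Cr\}$, which is a $\bar g$-ball of radius $C$. Therefore
\begin{equation}\label{eq:size}
|\Om|\le C,\qquad D\le Cr^4,\qquad \|F\|_{L^2(\Om)}+\|\eta\|_{L^2(\Si)}\le Cr^2 .
\end{equation}
By \eqref{eq:reilly}, $|\Si|=N|\Om|+O(r^2)$.

The monotonicity formula \cite[\S17]{Si} bounds from below the area of $\Si$ in every unit $\bar g$-ball centred on $\Si$. Thus $|\Om|$ is bounded away from zero. Since $\Si$ is connected and has bounded area, its $\bar g$-diameter is bounded. By Lemma \ref{lem:bounds}, every point of $\Om$ is within $\bar g$-distance $2$ of $\Si$. We conclude that $\Om\subset\{\delta\le Cr\}$.

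From now on we use the coordinates $x\mapsto\exp_p(rx)$. In them, the sets $\Om$ lie in a fixed ball of $\RR^N$, and $\bar g$ converges smoothly to the Euclidean metric.

{\bf Step 2.} \emph{The limit is a union of unit balls.} Extended by zero, the functions $u$ are uniformly Lipschitz, so they converge uniformly to some $u_\infty$. In $U:=\{u_\infty<0\}$ the convergence is locally smooth, by interior estimates. By \eqref{eq:size}, we have $\na^2u_\infty=I$ and $|\na u_\infty|^2=1+2u_\infty$ in $U$.

Hence, on each component of $U$, we have $u_\infty=\frac12(|x-z|^2-1)$ for some $z$. Since $u_\infty$ vanishes on the boundary of the component, the component is the unit ball centred at $z$. Thus $U$ is a disjoint union of finitely many unit balls $U_1,\dots,U_m$, with centres $z_1,\dots,z_m$. On $U_i$ we write $y:=x-z_i$, so that $\xi\to y$ there.

Lemma \ref{lem:moments}(ii) with $A=1$ and $j=1$ gives
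\[
|\Om|=(N+2)\int_\Om v+O(r^2)\to(N+2)\int_U(-u_\infty)=|U| .
\]
So $m\ge1$, and $\Om\to U$ in measure. Also $|\Si|\to N|U|=|\pa U|$. By lower semicontinuity of the perimeter on open sets, the area measures of $\Si$ converge weakly to that of $\pa U$.

{\bf Step 3.} \emph{The first correction is the same on every ball.} Extend $E$ and $P$ by zero. By \eqref{eq:size}, $r^{-2}E$ and $r^{-2}P$ converge weakly in $L^2$ to some $E_0$ and $P_0$, which vanish outside $U$. Similarly, the measures $r^{-2}\eta\,dS|_\Si$ converge weakly to $\eta_0\,dS|_{\pa U}$ for some $\eta_0\in L^2(\pa U)$. By lower semicontinuity,
\begin{equation}\label{eq:lsc}
\liminf r^{-4}D\ge\int_U|E_0|^2+(N-1)\int_{\pa U}\eta_0^2 .
\end{equation}
Passing to the limit in $\na P=E\xi$ gives $\na P_0=E_0y$ in $U_i$. In particular, $P_0\in H^1(U_i)$.

Let $\phi\in C^\infty(\RR^N)$. We divide the identity $\int_\Si\phi P(1+\eta)=\int_\Om\dv(\phi P\xi)$ by $r^2$ and pass to the limit, using \eqref{eq:bdry}. This gives
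\[
\int_{\pa U}\phi\,\eta_0=\sum_{i=1}^m\int_{U_i}\dv(\phi P_0\,y).
\]
Two of the spheres $\pa U_i$ have at most one common point. Hence $\eta_0$ is the trace of $P_0$ on each $\pa U_i$. In the same way, \eqref{eq:green} and $r^{-2}D\to0$ give
\[
\sum_{i=1}^m\Big(\int_{U_i}\big(\na\phi\cdot\na P_0+\phi\Ric_p(y,y)\big)+(N-1)\int_{\pa U_i}\phi P_0\Big)=0 ,
\]
where $\Ric_p$ is the Ricci tensor of $g$ at $p$. Points have zero capacity, so the functions $\phi$ that vanish on all the other balls are dense in $H^1(U_i)$. Thus $P_0$ is the weak solution of the coercive problem
\[
\De P_0=\Ric_p(y,y)\ \text{ in }U_i,\qquad \pa_\nu P_0+(N-1)P_0=0\ \text{ on }\pa U_i .
\]
Therefore $P_0=P_*(y)$ on $U_i$, where $P_*$ depends only on the curvature of $g$ at $p$.

By the Ricci identity, $\na_aE_{bc}-\na_bE_{ac}$ is a contraction of the curvature tensor of $\bar g$ with $\xi$. In the limit, $\pa_a(E_0)_{bc}-\pa_b(E_0)_{ac}$ is the same contraction of the curvature tensor of $g$ at $p$ with $y$. We also have $\tr E_0=0$ and $E_0y=\na P_*$. These three conditions determine the symmetric tensor $E_0$. Indeed, the difference of two solutions is $\na^2\psi$, with $\psi$ harmonic and $(\na^2\psi)y=0$. Then $\na\psi$ is constant along rays, and hence constant.

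So $E_0=E_*(y)$ on $U_i$, where $E_*$ depends neither on $i$ nor on the sequence. Now \eqref{eq:lsc} reads
\begin{equation}\label{eq:lsc2}
\liminf r^{-4}D\ge m\,D_*,\qquad D_*:=\int_{|y|<1}|E_*|^2+(N-1)\int_{|y|=1}P_*^2 .
\end{equation}

{\bf Step 4.} \emph{There is only one ball.} We divide \eqref{eq:balance}, with $X=X_0$, by $r^4$ and pass to the limit. By \eqref{eq:h0} and Step 1, $\int h_0:d\cQ=D+O(r^6)$. Moreover, $X_0(\Sc)=r^2\,\na^2\Sc_p(x,x)+O(r^3)$ in $\Om$.

By \eqref{eq:size}, the first, second and fourth types of terms in \eqref{eq:rem} contribute $O(r^5)$ to $\cR(h_0)$. The tensors $r^{-2}A_2$ and $r^{-4}A_4$ converge uniformly to constant tensors, which are determined by the jet of $g$ at $p$. The factors $v$ and $\xi$ are bounded and converge almost everywhere in $U$, and $|\Om\setminus U|\to0$. By Step 3, the two remaining types of terms, divided by $r^4$, converge to a sum of $m$ equal integrals, one over each $U_i$. Hence
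\[
r^{-4}\,\cR(h_0)\to m\,R_*,
\]
where the number $R_*$ does not depend on the sequence.

Set $J:=\int_{|y|<1}\na^2\Sc_p(y,y)\,dy$, and let $\omega_N$ be the volume of the Euclidean unit ball. Writing $x=z_i+y$ on $U_i$, we obtain
\begin{equation}\label{eq:limit}
\lim r^{-4}D=m\,(c_NJ-R_*)+c_N\,\omega_N\sum_{i=1}^m\na^2\Sc_p(z_i,z_i).
\end{equation}

To identify $c_NJ-R_*$, we apply what we have proved so far to a sequence of Ye's spheres $S_r$. For them, $m=1$ and $z_1=0$ by Proposition \ref{prop:Ye}. By the same proposition, the enclosed domain with the metric $\bar g$ can be pulled back to the unit ball, with a metric that differs from the Euclidean one by $O(r^2)$ in every $C^k$ norm. By Schauder estimates, $r^{-2}E$, $r^{-2}P$ and $r^{-2}\eta$ are then bounded in $C^1$, so they converge uniformly. Thus $r^{-4}D\to D_*$ for Ye's spheres, and \eqref{eq:limit} gives $c_NJ-R_*=D_*$.

We return to the original sequence. Now \eqref{eq:lsc2} and \eqref{eq:limit} yield
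\[
\sum_{i=1}^m\na^2\Sc_p(z_i,z_i)\ge0 .
\]
Since $\na^2\Sc_p$ is negative definite, every $z_i$ is $0$. The balls are disjoint, so $m=1$.

{\bf Step 5.} \emph{Conclusion.} The rescaled hypersurfaces have mean curvature $1$, and their area measures converge to that of the unit sphere. By the monotonicity formula, they converge in the Hausdorff distance. By Allard's regularity theorem \cite[\S24]{Si} and Schauder estimates, for large $k$ they are radial graphs that converge smoothly to the unit sphere.

Moving the centre by a rescaled vector $a$ changes the graph function by $-a\cdot\omega$ to first order. By the inverse function theorem, we can therefore write $\Si_k=\Si(r_k,p_k,w_k)$, where $p_k\to p$, $w_k\to0$ in $C^{2,\alpha}$, and $w_k$ is orthogonal to the linear functions. Proposition \ref{prop:Ye} gives $\Si_k=S_{r_k}$ for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
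Let $r_k:=1/H_k$ and $\Lambda_k:=D_k+c_Nr_k^2|\Om_k|$. We view $\cQ_k$ as a measure with values in endomorphisms. By \eqref{eq:errors}, along a subsequence
\[
\Lambda_k^{-1}\cQ_k\rightharpoonup T,\qquad \Lambda_k^{-1}c_Nr_k^2|\Om_k|\to\theta\in[0,1].
\]
Since $\tr\cQ_k=\cD_k$, the measure $\tr T$ is the limit of $\Lambda_k^{-1}\cD_k$ and has mass $1-\theta$. By Lemma \ref{lem:bounds}, $\Om_k$ lies within $g$-distance $2r_k$ of $\pa\Om_k$. Hence $T$ is supported in $K$.

A fixed smooth function $\phi\ge0$ on $M$ has $\bar g$-gradient of size $O(r_k)$. So \eqref{eq:Q} and \eqref{eq:poinc} give
\[
\int\phi\,d|\cQ_k|\le C(N)\int\phi\,d\cD_k+O(r_k)\,D_k ,
\]
and therefore $|T|\le C(N)\tr T$. Finally, \eqref{eq:errors} gives $|\cR(h)|\le C\,r_k\Lambda_k\|X\|_{C^5}$. Dividing \eqref{eq:balance} by $\Lambda_k$ and letting $k\to\infty$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

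\bibitem{Be} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{Br} S. Brendle, \emph{Constant mean curvature surfaces in warped product manifolds}, Publ. Math. Inst. Hautes \'Etudes Sci. 117 (2013).

\bibitem{BM} A. Butscher and R. Mazzeo, \emph{CMC hypersurfaces condensing to geodesic segments and rays in Riemannian manifolds}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 11 (2012).

\bibitem{CM} G. Ciraolo and F. Maggi, \emph{On the shape of compact hypersurfaces with almost-constant mean curvature}, Comm. Pure Appl. Math. 70 (2017).

\bibitem{Dr} O. Druet, \emph{Sharp local isoperimetric inequalities involving the scalar curvature}, Proc. Amer. Math. Soc. 130 (2002).

\bibitem{FZ} A. Figalli and Y. R.-Y. Zhang, \emph{Sharp stability of Alexandrov's theorem for $C^1$ domains in the small-excess regime}, arXiv:2606.13335.

\bibitem{JN} V. Julin and J. Niinikoski, \emph{Quantitative Alexandrov theorem and asymptotic behavior of the volume preserving mean curvature flow}, Anal. PDE 16 (2023).

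\bibitem{KKS} N. Korevaar, R. Kusner and B. Solomon, \emph{The structure of complete embedded surfaces with constant mean curvature}, J. Differential Geom. 30 (1989).

\bibitem{LM} T. Lamm and J. Metzger, \emph{Small surfaces of Willmore type in Riemannian manifolds}, Int. Math. Res. Not. (2010).

\bibitem{La} P. Laurain, \emph{Concentration of CMC surfaces in a 3-manifold}, Int. Math. Res. Not. (2012).

\bibitem{MP} R. Magnanini and G. Poggesi, \emph{On the stability for Alexandrov's Soap Bubble theorem}, J. Anal. Math. 139 (2019).

\bibitem{MMP} F. Mahmoudi, R. Mazzeo and F. Pacard, \emph{Constant mean curvature hypersurfaces condensing on a submanifold}, Geom. Funct. Anal. 16 (2006).

\bibitem{Na} S. Nardulli, \emph{The isoperimetric profile of a smooth Riemannian manifold for small volumes}, Ann. Global Anal. Geom. 36 (2009).

\bibitem{Pa} F. Pacard, \emph{Constant mean curvature hypersurfaces in Riemannian manifolds}, Riv. Mat. Univ. Parma (7) 4 (2005).

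\bibitem{PX} F. Pacard and X. Xu, \emph{Constant mean curvature spheres in Riemannian manifolds}, Manuscripta Math. 128 (2009).

\bibitem{Po} G. Poggesi, \emph{Bubbling and quantitative stability for Alexandrov's Soap Bubble Theorem with $L^1$-type deviations}, arXiv preprint, May 2024.

\bibitem{Re} R. C. Reilly, \emph{Applications of the Hessian operator in a Riemannian manifold}, Indiana Univ. Math. J. 26 (1977).

\bibitem{Si} L. Simon, \emph{Lectures on geometric measure theory}, Proc. Centre Math. Anal. Austral. Nat. Univ. 3, 1983.

\bibitem{We} H. F. Weinberger, \emph{Remark on the preceding paper of Serrin}, Arch. Rational Mech. Anal. 43 (1971).

\bibitem{Ye} R. Ye, \emph{Foliation by constant mean curvature spheres}, Pacific J. Math. 147 (1991).

\end{thebibliography}

\end{document}
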